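\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bK}{\mathbf K}
\newcommand{\bN}{\mathbf N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[1]{\vspace{0.2cm}\noindent\textit{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}

\title{A general derivation of the KPZ equation for stochastic wave trains and patterns}
\author{Claude}
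\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we determine the long-time effect of weak, spatially homogeneous noise on periodic traveling waves and stationary patterns on the real line. We work with a general system of reaction-diffusion equations, possibly with a nonlocal term of neural field type, and assume only that the pattern is diffusively spectrally stable. We first describe the solution exactly through the positions of its crests. We then show that under noise of amplitude $\eps$ the pattern survives beyond the time $\eps^{-4}$, and that its crests follow a solution of the Kardar--Parisi--Zhang equation with explicit coefficients, up to an error which is a power of $\eps$. When the nonlinear and noise coefficients do not vanish, it follows that the position of a crest develops Tracy--Widom fluctuations of order $t^{1/3}$. The proof uses neither a comparison principle for the system nor an invariant measure.
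\end{abstract}

\section{Introduction}
Spatially periodic waves and patterns occur in oscillating chemical reactions, in excitable tissue, in models of the cortex, and wherever a Turing instability takes place. Mathematically, their response to noise is much less well understood than that of a single front or pulse.

For a single wave, Inglis and MacLaurin \cite{IM}, building on \cite{BW,KS}, defined the position by an orthogonality condition, found its exact dynamics, proved local stability and began the study of the long-time behavior. Much has been achieved since. General waves are now known to persist for exponentially long times \cite{HH2,M}, their speed and shape have been expanded in the noise amplitude \cite{HH1}, and synchronization and fluctuation theorems are available \cite{KW,XZZ,EFHP}. Throughout this theory the eigenvalue associated with translation is isolated, and the position is a single, essentially Brownian, coordinate.

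Turing patterns are among the applications proposed in \cite{IM}, but on an unbounded domain they lie outside these results. The derivative of a periodic profile is not square integrable, there is no spectral gap, and each crest is moved by its own noise. The position becomes a field, and one would like to know its law.

Physicists have long had an answer. Formal phase reduction \cite{Ku,GMSB} predicts that the phase of a noisy oscillating medium obeys the equation of Kardar, Parisi and Zhang \cite{KPZ},
\begin{equation}\label{kpz}
\partial_th=\nu\,\partial_x^2h+\lambda(\partial_xh)^2+\Gamma\xi ,
\end{equation}
where $\xi$ is space-time white noise. The resulting scaling laws have been observed experimentally \cite{Fo}. The prediction is delicate because the noise acts on the scale of one wavelength. The phase is therefore rough, \eqref{kpz} needs renormalization, and the terms discarded by a formal reduction are not pointwise negligible on the relevant time scale.

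Here we prove this prediction for every diffusively stable periodic wave of the system
\begin{equation}\label{main}
du_t=\big[D\partial_x^2u_t+f(u_t)+w*g(u_t)\big]dt+\eps\,Q*dW_t,\qquad x\in\R .
\end{equation}
The correlation length of the noise is fixed, and the wave need not be close to a bifurcation. Our main result (Theorem \ref{thm}) couples $u$ to a solution of \eqref{kpz}, on the space scale $\eps^{-2}$ and the time scale $\eps^{-4}$. The coupling lasts for a time that is longer than $\eps^{-4}$ by a power of $\eps^{-1}$, and this yields Tracy--Widom fluctuations for the position of a crest (Corollary \ref{cor}).

There are two main ideas. The first is to impose a local form of the orthogonality condition of \cite{IM} at each crest, and to read the noise in coordinates attached to the crests. The equation then becomes an iteration of independent random maps that commute exactly with a common displacement of all crests. The second is to compare the Taylor coefficients of these maps, after $\ell^2$ steps, with those of the KPZ flow. As $\ell$ grows the differences contract, except in three directions: a constant, a drift, and the coefficient $\lambda$. The only probabilistic cancellation needed is the additivity of variances.

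The paper is organized as follows. Section \ref{s:setting} lists our assumptions and Section \ref{s:ex} gives examples. The main results are stated in Section \ref{s:result}. In Section \ref{s:track} we construct the random maps, in Section \ref{s:lin} we study their linearization, and Section \ref{s:long} contains the nonlinear analysis.

\vspace{0.3cm}
\noindent\textit{Notation:} The constants $C,c_0>0$ do not depend on $\eps$ and may change from line to line. We write $*$ for convolution in space, $p_t$ for the heat kernel of $\nu\partial_x^2$, and $\osc_\ell h=\sup_{|x-y|\le\ell}|h(x)-h(y)|$.

\section{General setting}\label{s:setting}
In \eqref{main}, $u$ takes values in $\R^d$ and $W$ is a cylindrical Wiener process on $L^2(\R;\R^d)$.

\begin{assump}\label{a1}
The matrix $D$ is symmetric and positive definite. The maps $f,g:\R^d\to\R^d$ are smooth, with bounded derivatives of every positive order. The kernels $w,Q:\R\to\R^{d\times d}$ are smooth and compactly supported.
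\end{assump}

Under this assumption \eqref{main} has a unique mild solution of at most polynomial growth, by Picard iteration in a weighted supremum norm. Suppose that for $\eps=0$ it has a nonconstant periodic solution $\varphi(x-ct)$, where $c=0$ is allowed. We choose the unit of length so that the period is $1$. Set
\[
\cL y=Dy''+cy'+f'(\varphi)y+w*(g'(\varphi)y),
\]
and let $\cL_\sigma=e^{-i\sigma x}\cL e^{i\sigma x}$ act on $1$-periodic functions. We impose the usual conditions of diffusive stability (see \cite{DSSS,JNRZ}).

\begin{assump}\label{a2}
Assume that:
\begin{itemize}
\item[(i)] $0$ is an algebraically simple eigenvalue of $\cL_0$, and the rest of its spectrum has negative real part;
\item[(ii)] for $0<|\sigma|\le\pi$ the spectrum of $\cL_\sigma$ has negative real part;
\item[(iii)] the eigenvalue of $\cL_\sigma$ that continues $0$ is $\mu(\sigma)=iv\sigma-\nu\sigma^2+O(\sigma^3)$ with $\nu>0$.
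\end{itemize}
\end{assump}

By (i) and the implicit function theorem, $\varphi$ belongs to a smooth family of waves with period $P$ near $1$ and speed $c(P)$, unique up to translation. Let $\psi$ be the periodic function with $\cL_0^*\psi=0$ and $\int_0^1\psi\cdot\varphi'=1$, and put $Q^\dagger(x)=Q(-x)^T$. The remaining coefficients of \eqref{kpz} are
\begin{equation}\label{coef}
\lambda=\tfrac12c''(1),\qquad \Gamma^2=\int_0^1|Q^\dagger*\psi|^2dx .
\end{equation}
For $\lambda\ne0$, a solution of \eqref{kpz} means the Cole--Hopf solution $h=(\nu/\lambda)\log Z$, where $\partial_tZ=\nu\partial_x^2Z+(\lambda\Gamma/\nu)Z\xi$ in the It\^o sense \cite{BC,BG}. For $\lambda=0$ the equation is linear.

\section{Examples}\label{s:ex}
Polynomial nonlinearities are understood to be cut off outside a large ball.

\subsection{Wave trains}
The complex Ginzburg--Landau equation $\partial_tu=\partial_x^2u+u-(1+i\gamma)|u|^2u$ has the solutions $\rho e^{i(kx-\gamma\rho^2t)}$ with $\rho^2=1-k^2$. A perturbation of the complex amplitude with wave number $s$ has the growth rates
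\[
-s^2-\rho^2\pm\sqrt{\rho^4+4k^2s^2+4i\gamma k\rho^2s}.
\]
Their real parts are at most $-s^2(1-2k^2(1+\gamma^2)/\rho^2)$. After rescaling the period, Assumption \ref{a2} therefore holds for $0<k^2<1/(3+2\gamma^2)$. In the original units $c(P)=\gamma(P/2\pi-2\pi/P)$, so that $\lambda\neq0$ whenever $\gamma\ne0$. Moreover $\Gamma\neq0$ if the Fourier transform of $Q$ is invertible at $k$.

\subsection{Turing patterns and neural fields}
If $c=0$ and both $w$ and $\varphi$ are even, then reflection maps the family of waves to itself. Hence $c(P)\equiv0$ and $\lambda=0$. Diffusively stable patterns of this kind exist, for instance, in the Brusselator \cite{SZJV}. The choice $f(u)=-u$, with $g$ a vector of sigmoids, gives a neural field with $d$ populations and diffusive coupling. Our results apply to any of its periodic waves that satisfies Assumption \ref{a2}.

\section{The stochastic wave train}\label{s:result}
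After a translation we can choose $\omega\in C_c^\infty((-\frac18,\frac18);\R^d)$ with $\int\omega\cdot\varphi'=1$. We call $\beta$ a \textit{crest} of $u_t$ if
\begin{equation}\label{phase}
\int\omega(y)\cdot\big(u_t(\beta+y)-\varphi(y)\big)dy=0 .
\end{equation}
There is $\delta_0\in(0,\frac18)$ such that, if $u_t(x+\cdot)$ is uniformly close enough to $\varphi$ on $[-1,1]$, then exactly one crest lies within $\delta_0$ of $x$.

Fix $\chi\in C_c^\infty(-\frac34,\frac34)$, equal to $1$ on $[-\frac14,\frac14]$, with $\sum_n\chi(\cdot-n)=1$. For a sequence $\theta$ set
\[
\tilde\theta(y)=\sum_n\theta_n\chi(y-n),\qquad \Psi_\theta(y)=y+\tilde\theta(y).
\]
Let $h_0$ be bounded and Lipschitz. We start \eqref{main} from the modulated wave $u_0=\varphi\circ\Psi_\theta^{-1}$ with $\theta_n=h_0(\eps^2n)$. It has crests $\beta_n(0)=n+\theta_n$. For integer $t$, let $\beta_n(t+1)$ be the unique crest of $u_{t+1}$ within $\delta_0$ of $\beta_n(t)+c$, as long as there is one.

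\begin{thm}\label{thm}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. Let $\kappa=1/300$ and $A>0$. There are deterministic numbers $a_\eps,b_\eps$, both $O(\eps^{2-s})$ for every $s>0$, with the following property. For small $\eps$ there is, on an extension of the probability space, a solution $h$ of \eqref{kpz} with initial condition $h_0$ such that, with probability at least $1-\eps^A$, for all integers $0\le t\le\eps^{-4-\kappa}$ and $|n|\le\eps^{-A}$ the crest $\beta_n(t)$ is defined and
\begin{gather}
\sup_{|y|\le1}|u_t(\beta_n(t)+y)-\varphi(y)|\le\eps^\kappa,\label{shape}\\
\Big|\beta_n(t)-n-(c+a_\eps)t-h\big(\eps^4t,\ \eps^2(n+(v+b_\eps)t)\big)\Big|\le\eps^\kappa .\label{pos}
\end{gather}
\end{thm}

\begin{cor}\label{cor}
Let $u_0=\varphi$ and $\Gamma\neq0$, and let $t=t_\eps\le\eps^{-4-\kappa}$ be integers with $\eps^4t\to\infty$.
\begin{itemize}
\item[(i)] If $\lambda\ne0$, then with $c_\eps=c+a_\eps-\lambda^3\Gamma^4\eps^4/(48\nu^4)$ and the real cube root,
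\[
\frac{\beta_0(t)-c_\eps t}{\big(\lambda\Gamma^4\eps^4t/(16\nu^2)\big)^{1/3}}
\]
converges in law to the GOE Tracy--Widom distribution.
\item[(ii)] If $\lambda=0$, then $\big(\beta_0(t)-(c+a_\eps)t\big)/\big(\eps\Gamma(t/2\pi\nu)^{1/4}\big)$ converges in law to a standard Gaussian.
\end{itemize}
\end{cor}

\begin{rem}
We have not optimized $\kappa$, and $a_\eps,b_\eps$ are constructed in the proof rather than given in closed form. The theorem makes no claim about the limit $t\to\infty$ at fixed $\eps$. The matrix $D$ may be small, but we use its positivity in Lemma \ref{step}, so neural fields with $D=0$ are not covered.
\end{rem}

\subsection{Comparison with previous work}
Without noise, modulations of a wave train are known to obey a viscous Hamilton--Jacobi or Burgers equation \cite{DSSS,SSSU,JNRZ,dR}. We borrow from that literature the use of coordinates that follow the modulation.

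The KPZ equation has been derived from particle systems with a microscopic Cole--Hopf transform \cite{BG}, from models with an explicit invariant measure \cite{GP}, and from scalar growth models \cite{HQ,AC}. The closest results are those of Hairer and Quastel \cite{HQ} and of Adhikari and Chatterjee \cite{AC}. In both, the height is the only unknown and the linear part is a given diffusion. In \eqref{main} the height must be extracted from a system with periodic coefficients, and is coupled to infinitely many fast modes. We know of no earlier derivation of \eqref{kpz} for periodic waves. The idea of iterating over scales and isolating the non-contracting directions comes from the renormalization group method of \cite{BKL}, which was applied to KPZ in \cite{KM}.

\section{Tracking the crests}\label{s:track}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. We pass to the frame moving with speed $c$. This adds $c\partial_xu$ to the equation and leaves the law of the noise unchanged. Put $N=\lceil\eps^{-A-5}\rceil$. Until the last step of the proof of Theorem \ref{thm}, the noise and the initial condition are taken to be $N$-periodic.

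An event holds \textit{with high probability} if its complement has probability $O(N^{-B})$ for every $B$. We write $x\prec y$ if, for every $s>0$, we have $x\le N^sy$ for small $\eps$ (with high probability, if $x$ is random). All such bounds are uniform in scales, positions and inputs.

Call $[n-\frac12,n+\frac12]$ the $n$-th \textit{cell}, and let $\cH=H^1((-\frac12,\frac12);\R^d)$. A \textit{state} is a sequence $X=(\theta_n,z_n)_{n\in\Z}$ in $\R\times\cH$. We identify $z$ with the function on $\R$ that equals $z_n(\cdot-n)$ on the $n$-th cell, and write $\theta_n(X)$ for the first components. Set
\[
\nabla X=(\theta_{n+1}-\theta_n,z_n)_n,\qquad \one=(1,0)_n,\qquad e=(n,0)_n .
\]
We consider states for which $\nabla X$ is $N$-periodic. This includes the tilt $e$. The state $X^t$ of the solution is given by
\[
\theta^t_n=\beta_n(t)-n-ct,\qquad z^t=u_t\circ\Psi_{\theta^t}-\varphi ,
\]
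where $\beta_n$ refers to the original frame and $u_t$ to the moving one.

With $\Psi=\Psi_{\theta^t}$, define the noise seen from the crests by
\[
\langle\zeta^t(s),\phi\rangle=\big\langle W_{t+s}-W_t,\ (\phi/\sqrt{\Psi'})\circ\Psi^{-1}\big\rangle,\qquad 0\le s\le1 .
\]
If the crests are undefined, or $\Psi$ is not a diffeomorphism, we use the identity in place of $\Psi$. The map applied to $\phi$ is an isometry of $L^2(\R/N\Z)$ and is known at time $t$. Hence the $\zeta^t$ are independent cylindrical Wiener processes. Their restrictions $\zeta^t_n$ to the cells of one period are i.i.d.\ Gaussian elements of $\mathcal E=C([0,1];\cH^*)$.

\begin{lem}\label{step}
For every $J$ there is a map $G$, from a ball around $0$ in $\ell^\infty(\Z;\R\times\cH\times\mathcal E)$ to $\ell^\infty(\Z;\R\times\cH)$, such that
\begin{equation}\label{iter}
X^{t+1}=(\theta^t,0)+G(\nabla X^t,\eps\zeta^t)
\end{equation}
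whenever the argument lies in the ball. It has $J+1$ bounded derivatives, commutes with shifts of $\Z$, and satisfies $G(0)=0$. Moreover, let $\mathsf w$ be a positive sequence with $|\log\mathsf w_{n+1}-\log\mathsf w_n|\le1$. Then each derivative $G^{(j)}(0)$ is bounded, uniformly in $\mathsf w$, when its value and one of its arguments are measured in the norm $\sup_n\mathsf w_n|\cdot_n|$.
\end{lem}

\begin{proof}
Let $U_s=u_{t+s}\circ\Psi$ and $\partial_\Psi=(\Psi')^{-1}\partial_y$. Then $U_0=\varphi+z$ and
\begin{gather*}
dU=\Big[D\partial_\Psi^2U+c\partial_\Psi U+f(U)+\int w\big(\Psi(\cdot)-\Psi(y')\big)g(U(y'))\Psi'(y')dy'\Big]ds+d\Xi,\\
\Xi_s(y)=\big\langle\eps\zeta(s),\ Q(\Psi(y)-\Psi(\cdot))\sqrt{\Psi'}\big\rangle .
\end{gather*}
Only $\Psi'$ and differences of $\Psi$ over bounded distances occur. In every $C_b^j$ norm, these are smooth functions of the increments of $\theta$. The operator $D\partial_\Psi^2+c\partial_\Psi$ is sectorial on $L^\infty$, with the fixed domain $W^{2,\infty}$, and depends analytically on these increments. The same is true on each $W^{j,\infty}$. The function $U-\Xi$ solves a semilinear parabolic equation with no stochastic integral. By smooth dependence on data and parabolic regularity \cite{He,Lu}, $U_1\in C_b^j$ is a smooth function of $(\nabla X,\eps\zeta)$ for every $j$.

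Since $\Psi'=1$ within distance $\frac14$ of $\Z$, the displacement $\delta_n=\theta^{t+1}_n-\theta^t_n$ solves
\[
\int\omega(y-\delta_n)\cdot U_1(n+y)dy=\int\omega\cdot\varphi .
\]
By the implicit function theorem it depends smoothly on $U_1$. Finally,
\[
z^{t+1}=U_1\circ\Psi^{-1}\circ\Psi_{\theta+\delta}-\varphi ,
\]
and $\Psi^{-1}\circ\Psi_{\theta+\delta}-\mathrm{id}$ is a smooth local function of $\delta$ and the increments of $\theta$. The composition loses finitely many derivatives of $U_1$, all of which are available.

At the origin, the derivatives of $U$ with respect to the data solve linear equations with operator $\cL$. Their sources are products and finite-range integrals of lower derivatives. Conjugation by a smooth interpolation of $\mathsf w$ changes $\cL$ only by lower-order terms with bounded coefficients. This gives the weighted bounds.
\end{proof}

\section{Linear stability}\label{s:lin}
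Let $X\mapsto\bK X+\eps\bN\zeta$ be the linearization of \eqref{iter} at $0$. Note that $\bK\one=\one$. On a single cell define
\[
\mathsf P(\theta,z)=\Big(\theta-\int\psi\cdot z,\ 0\Big),\qquad \mathsf P_1\zeta=\big(-\langle\zeta(1),Q^\dagger*\psi\rangle,\ 0\big).
\]

\begin{lem}\label{kernel}
For integer $t\ge1$, the operators $\bK^t$ and $\bK^{t-1}\bN$ are convolutions on $\Z$. Their kernels equal $p_t(n+vt)\mathsf P$ and $p_t(n+vt)\mathsf P_1$ respectively, up to errors of norm at most
\begin{equation}\label{err}
Ct^{-1}e^{-c_0|n+vt|/\sqrt t}.
\end{equation}
\end{lem}

\begin{proof}
By the weighted bounds, $\bK$ and $\bN$ are convolutions whose symbols $\hat\bK(\sigma)$ and $\hat\bN(\sigma)$ are analytic in a strip. To first order, the state $X$ represents the perturbation $\mathsf RX=z-\tilde\theta\varphi'$ of $\varphi$. Conversely, a perturbation $y$ has the state
\[
\mathsf Cy=(\theta,\ y+\tilde\theta\varphi'),\qquad \theta_n=-\int\omega(\cdot-n)\cdot y .
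\]
Thus $\bK=\mathsf Ce^{\cL}\mathsf R$ and $\mathsf R\mathsf C=I$. It follows that $\hat\bK(\sigma)$ has the same nonzero spectrum as $e^{\cL_\sigma}$, with the same multiplicities. For small $\sigma$ it has the simple dominant eigenvalue $e^{\mu(\sigma)}$. For the remaining real $\sigma$ its spectral radius is uniformly less than $1$. At $\sigma=0$ the spectral projection of $\cL_0$ is $\varphi'\langle\psi,\cdot\rangle$, and $\mathsf C\varphi'=-\one$. So the projection for $\hat\bK(0)$ is $\mathsf P$, and $\mathsf P\hat\bN(0)=\mathsf P_1$.

The kernel of $\bK^t$ is $\frac1{2\pi}\int_{-\pi}^\pi e^{i\sigma n}\hat\bK(\sigma)^td\sigma$. Move the contour to $\operatorname{Im}\sigma=\pm c_0/\sqrt t$, taking the sign of $n+vt$. On this line $|e^{i\sigma(n+vt)}|$ is the exponential in \eqref{err}, and
\[
\big\|e^{-i\sigma vt}\hat\bK(\sigma)^t-e^{-\nu t\sigma^2}\mathsf P\big\|\le C(|\sigma|+t|\sigma|^3)e^{-\nu t|\sigma|^2/2}+Ce^{-c_0t}.
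\]
Integration proves the first claim. The second follows in the same way.
\end{proof}

For $\ell\ge1$ we measure states by
\[
[X]_\ell=\ell^{1/4}\Big(\sup_n\|z_n\|_\cH+\sup_{0<|n-m|\le\ell}\frac{|\theta_n-\theta_m|}{|n-m|^{1/4}}\Big),\qquad \|X\|_\ell=\sup_n|\theta_n|+[X]_\ell .
\]
We use the same notation for a function $h$ on $\R$, with $z=0$ and real $n,m$. For $\ell\le\ell'$,
\begin{equation}\label{norms}
[X]_\ell\le(\ell/\ell')^{1/4}[X]_{\ell'},\quad [X]_{\ell'}\le C(\ell'/\ell)[X]_\ell,\quad \|X\|_{\ell'}\le C(\ell'/\ell)^{1/4}\|X\|_\ell .
\end{equation}
Let $\hat\theta$ be the piecewise linear interpolation of $\theta$, and let $\iota h=(h(n),0)_n$. Put
\[
P_th=(p_t*h)(\cdot+vt),\qquad \cK_tX=\iota P_t\hat\theta\quad(t>0),\qquad \cK_0=I .
\]

The first components of $\mathsf P_1\zeta^t_n$ are i.i.d.\ Gaussians of variance $\Gamma^2$. Using extra randomness, independent from one space-time cell to another, we construct an $N$-periodic white noise $\xi$ such that these variables are the integrals of $\Gamma\xi$ over $[t,t+1]\times[n-\frac12,n+\frac12]$. \textit{This defines the coupling.}

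\begin{cor}\label{lin}
Let $1\le t\le\eps^{-4}$ be an integer.
\begin{itemize}
\item[(i)] $\|(\bK^t-\cK_t)X\|_{\sqrt t}\le Ct^{-1/8}[X]_{\sqrt t}$.
\item[(ii)] If $1\le\ell\le\sqrt t\le\ell'$, then $[\bK^tX]_\ell\le C(\ell/\ell')^{1/4}[X]_{\ell'}$ and $\|\bK^tX\|_\ell\le C\|X\|_\ell$.
\item[(iii)] Each cell of $\sum_{s<t}\bK^{t-1-s}\bN\zeta^s-\Gamma\iota\int_0^tP_{t-s}\xi(ds)$ has $L^2(\Omega)$ norm at most $C$.
\end{itemize}
\end{cor}

\begin{proof}
Put $\ell=\sqrt t$. The kernel of $\cK_t$ is $p_t(n+vt)$ times the projection on $\theta$, up to an error \eqref{err}. Both operators fix $\one$, so when we evaluate cell $n$ we may subtract $\hat\theta(n+vt)\one$ from $X$. The errors then contribute at most $C\ell^{-1}[X]_\ell$ to each cell, and hence at most $C\ell^{-3/4}[X]_\ell$ to the norm. What remains is the heat kernel applied to $\int\psi\cdot z_m$, which has norm at most $C\ell^{-1/4}[X]_\ell$. This proves (i). Part (ii) follows from (i), \eqref{norms} and the summability of the kernel. In (iii), the last unit of time contributes $O(1)$. At time lag $s\ge1$ the two kernels differ by an error of the form \eqref{err}, so the remaining variance is at most $C\sum_ss^{-3/2}$.
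\end{proof}

The next lemma identifies $\lambda$.

\begin{lem}\label{tilt}
Iterate \eqref{iter} without noise from $X^0=pe$. The coefficient of $p^2$ in the Taylor expansion of $\theta^t_0$ is $\lambda t+O(1)$.
\end{lem}

\begin{proof}
The iterates have $\nabla X^t=(p,z^t)$, independent of $n$, with $z^{t+1}=G_z(p,z^t)$ and $\theta^{t+1}_0-\theta^t_0=G_\theta(p,z^t)$. The derivative $\partial_zG_z(0,0)$ is the map induced by $\hat\bK(0)$ modulo $\one$, so its spectral radius is less than $1$. Hence $G_z(p,\cdot)$ has a locally unique fixed point $z_p$, which is smooth in $p$. The first two $p$-derivatives of $z^t$ at $p=0$ converge exponentially to those of $z_p$. This fixed point is the wave of period $1+p$, so $G_\theta(p,z_p)=c(1+p)-c(1)$. Summing over time gives the result.
\end{proof}

\section{Long-time behavior}\label{s:long}
Fix $J=800$, and let
\[
L=\big\lceil e^{\sqrt{\log N}}\big\rceil,\qquad M=L^2,\qquad \Lambda=\log^2N .
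\]
A \textit{level} is a number $\ell=L^i\le\eps^{-2}$ with $i\ge0$ an integer. There are $O(\sqrt{\log N})$ levels. Every fixed power of $L$ is $\prec1$, and every fixed power of $\log N$ is $L^{o(1)}$.

Let $b$ be a number with $|b|\prec1$, to be chosen below, and let $\cS_t$ be the Cole--Hopf flow of
\begin{equation}\label{ref}
\partial_th=\nu\partial_x^2h+(v+b\eps^2)\partial_xh+\lambda(\partial_xh)^2+\eps\Gamma\xi .
\end{equation}
For a level $\ell$ put $T=\ell^2$. Let $\Phi_\ell$ be the result of $T$ steps of \eqref{iter}, and let $\cR_\ell(X)=\iota\cS_T(\hat\theta)$. We expand both maps formally in $(X,\eps)$:
\[
\Phi_\ell(X)\sim\sum\eps^kF^{q,k}_\ell(X,\dots,X),\qquad \cR_\ell(X)\sim\sum\eps^kR^{q,k}_\ell(X,\dots,X).
\]
The coefficients of \textit{type} $(q,k)$ are symmetric and $q$-linear, and we keep those with $1\le q+k\le J$. Set $\Delta^{q,k}_\ell=F^{q,k}_\ell-R^{q,k}_\ell$.

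We have $F^{1,0}_\ell=\bK^T$ and $R^{1,0}_\ell=\cK_T$. Every other coefficient, and also $\Delta^{1,0}_\ell$, depends on its arguments only through $\nabla X$ and has periodic values. It is a polynomial of degree at most $k$ in the Gaussian noise, has the parity of $k$, and is shift covariant in law. (For $\cR_\ell$ see Lemma \ref{flow}.) For such a form we define
\[
|F|_\ell=\ell^{-k/2}\sup_{[X_i]_\ell\le1}\big(\E\|F(X_1,\dots,X_q)\|_\ell^2\big)^{1/2}.
\]
The supremum is over deterministic inputs. \textit{When $q=0$, we first subtract the constant $\E\theta_0(F)\one$ from $F$.}

The main estimate is the following.

\begin{prop}\label{jets}
One can choose $b$, with $|b|\prec1$, so that $|\Delta^{q,k}_\ell|_\ell\prec\ell^{-1/4}$ for all levels and all $1\le q+k\le J$.
\end{prop}

\subsection{Auxiliary lemmas}
On periodic states, $\|\cdot\|_\ell$ is equivalent to a maximum of at most $N^3$ Hilbert seminorms $|\cdot|_i$. Hypercontractivity \cite[Theorem 5.10]{Ja} bounds the $L^p$ norm of a Gaussian polynomial of degree $k$ by $(p-1)^{k/2}$ times its $L^2$ norm. By Minkowski's inequality this also holds for Hilbert-valued polynomials. Taking the exponent of order $\log N$, we obtain for a polynomial $Y$ of degree at most $J$ and each fixed $p$
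\begin{equation}\label{hyper}
\big(\E\|Y\|_\ell^p\big)^{1/p}\le C_p(\log N)^{J/2}\max_i\big(\E|Y|_i^2\big)^{1/2}.
\end{equation}
In particular $\|Y\|_\ell\prec(\E\|Y\|_\ell^2)^{1/2}$. Also, up to a power of $\log N$, the mean square norm of a sum of independent centered polynomials is at most the sum of their mean square norms.

\begin{lem}\label{flow}
Let $1\le\ell\le\eps^{-2}$ be real and $T=\ell^2$. Apart from $P_T$, the Taylor coefficients $S^{q,k}$ of $\cS_T$ have the properties listed above, and
\[
\big(\E\|S^{q,k}(h_1,\dots,h_q)\|_\ell^2\big)^{1/2}\prec\ell^{k/2}\prod_i\osc_\ell h_i .
\]
If $\varrho:=\osc_\ell h+\eps\sqrt\ell\le\eps^s$ for a fixed $s>0$, then the terms with $q+k\le J$ approximate $\cS_T(h)$ in $\|\cdot\|_\ell$ with an error $\prec\varrho^{J+1}$. Finally, $\|\cS_Th-\cS_Th'\|_\infty\le\|h-h'\|_\infty$.
\end{lem}

\begin{proof}
The flow preserves order and commutes with the addition of constants. This gives the last claim, and shows that the coefficients depend only on increments.

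Suppose that $\lambda\neq0$. Remove the drift $v$, and rescale space by $\ell$ and time by $\ell^2$. Then $Z=e^{\lambda h/\nu}$ solves, up to time $1$,
\[
\partial_tZ=\nu\partial_x^2Z+\mathsf b\,\partial_xZ+\mathsf aZ\xi,\qquad \mathsf a=\lambda\Gamma\eps\sqrt\ell/\nu,\quad \mathsf b=b\eps^2\ell ,
\]
where the noise has period at least $1$. Fix an interval $I$ of length $2$ and normalize $h$ to vanish at its center. Then $|h(y)|\le(2+\operatorname{dist}(y,I))\osc_1h$. We use the Wiener chaos expansion of $Z$ and the standard moment and H\"older estimates \cite{Wa,BC}. These need only Gaussian bounds on the heat kernel, which persist for bounded complex $\mathsf b$. They show that $Z_1|_I$ is an analytic function of $(h,\mathsf a,\mathsf b)$ on the complex unit ball, with values in $L^p(\Omega;C^{1/4}(I))$ and bounded by $C_p$, for every $p$. It equals $1$ at the origin.

Cauchy's estimates now bound its Taylor coefficients and remainders. The space $C^{1/4}(I)$ is a Banach algebra, so we may substitute this expansion into the series for the logarithm. For the remainder we do so on the event $\|Z_1-1\|_{C^{1/4}(I)}\le\frac12$, which has high probability when $\varrho\le\eps^s$. Covering a period by $O(N)$ intervals costs a factor $N^{1/p}$, and $p$ is arbitrary. The degree and parity of the coefficients are read off from the chaos expansion. If $\lambda=0$, the same argument applies directly to $h$.
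\end{proof}

\begin{lem}\label{local}
Let $F$ be a coefficient of $\Phi_\ell$ or $\cR_\ell$ of type other than $(1,0)$, evaluated at inputs with $[X_i]_\ell\le1$. Each of the following operations changes $\theta_n(F)$ by $O(N^{-B})$ in $L^2(\Omega)$, for every $B$:
\begin{itemize}
\item[(i)] altering $\nabla X_i$ at distance more than $\Lambda\ell$ from $n+vT+N\Z$, keeping $[X_i]_\ell\le C$;
\item[(ii)] resampling the noise at each time $t$ at distance more than $\Lambda\ell$ from $n+v(T-t)+N\Z$.
\end{itemize}
\end{lem}

\begin{proof}
By iterating Duhamel's formula, we write a coefficient of $\Phi_\ell$ as a sum of at most $CT^C$ trees of bounded size. The vertices are derivatives of $G$ at $0$, and the edges are powers of $\bK$. By multilinearity it suffices to alter one leaf. Along the path from that leaf to the root, use at time $t$ the weight
\[
\mathsf w_m=\exp\big(-c_1\operatorname{dist}(m,\ n+v(T-t)+N\Z)/\ell\big),
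\]
with $c_1>0$ small. Use supremum norms on the other branches. By Lemmas \ref{step} and \ref{kernel}, each vertex and edge costs at most $N^C$. (On an edge issuing from an input, sum by parts to express $\nabla\bK^tX$ through $\nabla X$.) The alteration has weighted size at most $N^Ce^{-c_1\Lambda}$, which proves the claim.

The coefficients of $\cR_\ell$ are polynomials in iterated It\^o integrals of heat kernels with drift $v$, and of their derivatives in the drift. For these the claim follows from Gaussian tails.
\end{proof}

We now come to the operator that governs the passage from level $\ell$ to level $L\ell$. Divide $[0,MT]$ into $M$ blocks of length $T$. For $\Delta=\Delta^{q,k}_\ell$, let $\Delta_j$ be the copy of $\Delta$ that uses the noise of block $j$, and set
\[
\sT\Delta(X_1,\dots,X_q)=\sum_{j=1}^M\cK_{(M-j)T}\,\Delta_j\big(\cK_{(j-1)T}X_1,\dots,\cK_{(j-1)T}X_q\big).
\]
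For the types $(2,0)$ and $(1,2)$ put $m_\ell=\ell^{-2}\,\E\theta_0(\Delta(e,\dots,e))$. For all other types put $m_\ell=0$.

\begin{lem}\label{contr}
If $q+k\ge2$ and $\eps$ is small, then
\[
|\sT\Delta|_{L\ell}\le L^{-1/3}|\Delta|_\ell+C|m_\ell|+N^{-1}.
\]
For type $(1,2)$ we also have $|\sT\Delta|_{L\ell}\le C|\Delta|_\ell$.
\end{lem}

\begin{proof}
Elementary heat kernel estimates and \eqref{norms} give
\begin{align*}
[\cK_{(j-1)T}X]_\ell&\le C\alpha_j[X]_{L\ell}, &\alpha_j&=L^{-1/4}j^{-3/8},\\
\|\cK_{(M-j)T}Y\|_{L\ell}&\le C\gamma_j\|Y\|_\ell, &\gamma_j&=\big(M/(M-j+1)\big)^{1/8}.
\end{align*}
By the triangle inequality,
\begin{equation}\label{tri}
|\sT\Delta|_{L\ell}\le CL^{-k/2}\sum_j\gamma_j\alpha_j^q\,|\Delta|_\ell .
\end{equation}
The sum is $O(L)$ for $q=1$, $O(1)$ for $q=2$, and $O(L^{-3/4})$ for $q\ge3$. This proves the last claim. It also gives a factor $CL^{-1/2}$ for all types except $(2,0)$, $(1,1)$, $(1,2)$ and $(0,k)$. For these we treat $\Delta-\E\Delta$ and $\E\Delta$ separately. In each case it suffices to obtain a factor $L^{-1/2}(\log N)^C$.

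\step{Centered parts.} The $M$ terms are independent. By \eqref{hyper}, the sum in \eqref{tri} may be replaced by $(\log N)^C(\sum_j\gamma_j^2\alpha_j^{2q})^{1/2}$. The square root is $O(1)$ for $q=1$ and $O(L)$ for $q=0$. This is enough except for type $(0,2)$.

For that type, Lemma \ref{local}(ii) shows that $\theta_n(\Delta_j)$ and $\theta_m(\Delta_j)$ have negligible covariance when $n,m$ are more than $3\Lambda\ell$ apart on the circle. Let $j<M$ and $t=(M-j)T$. Each nonzero seminorm that makes up $\|\cK_t\Delta_j\|_{L\ell}$ has the form $|\sum_nc_n\theta_n(\Delta_j)|$, with $\sum_nc_n^2\le C\gamma_j^2/\sqrt t$. Up to a negligible term, the variance of this sum is at most
\[
C\Lambda\ell\cdot\frac{\gamma_j^2}{\sqrt t}\cdot\ell^2|\Delta|_\ell^2=C\Lambda\gamma_j^2(M-j)^{-1/2}\ell^2|\Delta|_\ell^2 .
\]
We have $\sum_{j<M}\gamma_j^2(M-j)^{-1/2}+\gamma_M^2\le CL$. Taking the square root and including $L^{-k/2}=L^{-1}$, we obtain the required factor.

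\step{Means of type $(1,1)$ and $(0,k)$.} The first vanishes by parity. The second is a shift invariant state, so modulo constants it equals $(0,\bar z)$. Such a state is annihilated by $\cK_t$ for $t>0$. Only $j=M$ contributes, with a factor $CL^{1/4-k/2}\le CL^{-3/4}$.

\step{Means of type $(2,0)$ and $(1,2)$.} Here $q+k/2=2$. The terms $j=1$ and $j=M$ of \eqref{tri} are at most $CL^{-1/2}|\Delta|_\ell$. Let $1<j<M$, so that only the supremum of the first components of the output matters. If $[X]_{L\ell}\le1$, the state $Y=\cK_{(j-1)T}X$ has $z=0$. Its first differences are at most $C\alpha_j/\ell$, and its second differences are at most $C\alpha_jj^{-1/2}/\ell^2$.

Fix $n$, and let $p$ be the slope of $Y$ at $n+vT$. Let $Y'$ have the increments of $Y$ within distance $\Lambda\ell$ of $n+vT+N\Z$, and slope $p$ elsewhere. Then
\[
[Y']_\ell\le C\alpha_j,\qquad [Y'-pe]_\ell\le C\Lambda\alpha_jj^{-1/2}.
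\]
By Lemma \ref{local}(i) we may replace each argument $Y$ by $Y'$. By multilinearity we may then replace $Y'$ by $pe$. Up to a negligible term this gives
\[
\ell^{-k/2}\big|\E\theta_n(\Delta(Y_1,\dots,Y_q))\big|\le C\alpha_j^q\big(|m_\ell|+\Lambda j^{-1/2}|\Delta|_\ell\big).
\]
It remains to note that, for both types, $L^{-k/2}\sum_j\gamma_j\alpha_j^q\le C$ and $L^{-k/2}\sum_j\gamma_j\alpha_j^qj^{-1/2}\le CL^{-1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{jets}}
Say that $(q',k')$ \textit{precedes} $(q,k)$ if $q'+k'<q+k$, or if the sums are equal and $q'>q$. We argue by induction in this order. For the types $(1,0)$ and $(0,1)$ the claim follows from Corollary \ref{lin}(i), (iii) and \eqref{hyper}. Fix a type with $q+k\ge2$, and suppose that the claim holds for all preceding types. By Lemma \ref{flow}, the coefficients $F_\ell$ of those types, other than $\bK^T$, have norms $\prec1$.

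\step{Step 1: The recursion.} The map $\Phi_{L\ell}$ is the composition of $M$ independent copies of $\Phi_\ell$. Separate the linear part $\bK^T$ and iterate Duhamel's formula. Then $F^{q,k}_{L\ell}$ is a sum of at most $L^C$ rooted trees. Each vertex is a coefficient of $\Phi_\ell$, not of type $(1,0)$, attached to one block. Each of its arguments is an input or the value of a vertex in an earlier block, propagated by a power of $\bK^T$. The value of the root is propagated to the final time.

A vertex is independent of its arguments. So by conditioning, H\"older's inequality, \eqref{hyper} and Corollary \ref{lin}(ii), the norm of a tree is at most $L^C$ times the product of the norms of its vertices. The constants subtracted when $q=0$ do no harm, since $\bK$ fixes them and the vertices ignore them. There are $M$ trees that consist of one vertex of type $(q,k)$. All other trees contain only preceding types.

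The flow $\cS$ has the same expansion, with edges $P_{jT}$. Restricting a function $h$ to $\Z$ and interpolating changes it by at most $\ell^{-1/4}[h]_\ell$ in the supremum norm. By Lemma \ref{flow} we may do this before and after each vertex, at a total cost $\prec\ell^{-1/4}$. This turns the vertices into $R_\ell$ and the edges into $\cK_{jT}$.

We now subtract corresponding trees, changing one edge or vertex at a time. For edges we use Corollary \ref{lin}(i) and \eqref{norms}, and for vertices of preceding types we use the induction hypothesis. The result is
\begin{equation}\label{rec}
\Delta^{q,k}_{L\ell}=\sT\Delta^{q,k}_\ell+E_\ell,\qquad |E_\ell|_{L\ell}\le\ell^{-1/4}\big(L^C|\Delta^{q,k}_\ell|_\ell+N^{o(1)}\big).
\end{equation}

\step{Step 2: Iteration.} Write $x_\ell=|\Delta^{q,k}_\ell|_\ell$. We have $x_1\prec1$ by Lemmas \ref{step} and \ref{flow}. Suppose for the moment that
\begin{equation}\label{mass}
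|m_\ell|\prec\ell^{-1/4}.
\end{equation}
Lemma \ref{contr} and \eqref{rec} then give
\[
x_{L\ell}\le(L^{-1/3}+L^C\ell^{-1/4})x_\ell+N^{o(1)}\ell^{-1/4}.
\]
After a bounded number of levels, during which $x_\ell\prec1$, the bracket is at most $2L^{-1/3}\le\frac12L^{-1/4}$. Hence $x_\ell\prec\ell^{-1/4}$, as required.

\step{Step 3: Proof of \eqref{mass}.} For type $(2,0)$ we have $\theta_0(R^{2,0}_\ell(e,e))=\lambda\ell^2$. So $m_\ell=O(\ell^{-2})$ by Lemma \ref{tilt}.

For type $(1,2)$ we choose $b$, which does not enter any preceding type. First take $b=0$. By \eqref{rec} and the last claim of Lemma \ref{contr}, after a bounded number of levels we have $x_{L\ell}\le Cx_\ell+N^{o(1)}$. There are $O(\sqrt{\log N})$ levels, so $x_\ell\prec1$. Consequently $|m_\ell|\prec1$ and $|E_\ell|_{L\ell}\prec\ell^{-1/4}$.

Now evaluate \eqref{rec} at $e$. The state $\cK_te-e$ is constant and $\E\Delta(e)$ is shift invariant. Therefore $\E\theta_0(\sT\Delta(e))=M\,\E\theta_0(\Delta(e))$, and
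\[
|m_{L\ell}-m_\ell|\prec\ell^{-1/4}.
\]
If $\bar m$ is the value at the highest level, then $|m_\ell-\bar m|\prec\ell^{-1/4}$. The drift $b\eps^2$ adds $bT\iota\partial_xP_T\hat\theta$ to $R^{1,2}_\ell$, and so replaces $m_\ell$ by $m_\ell-b$. The choice $b=\bar m$ gives \eqref{mass}. \qed

\vspace{0.3cm}
It remains to record the constants that the norms ignore. Put
\[
C_\ell=\sum_{2\le k\le J}\eps^k\,\E\theta_0(\Delta^{0,k}_\ell).
\]
In the tree expansions of type $(0,k)$, the $M$ one-vertex trees carry the constant forward unchanged. All remaining contributions are $\prec\ell^{k/2}$. Hence $|C_{L\ell}-MC_\ell|\prec\eps^2\ell$, and also $|C_1|\prec\eps^2$. Let $\ell_*$ be the largest level not exceeding $\eps^{-19/10}$, and define
\[
T_*=\ell_*^2,\qquad a_\eps=C_{\ell_*}/T_*,\qquad b_\eps=b\eps^2 .
\]
Summing over levels, we find
\begin{equation}\label{const}
|a_\eps|\prec\eps^2,\qquad |C_\ell-a_\eps\ell^2|\prec\eps^2\ell\quad(\ell\le\ell_*).
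\end{equation}

\subsection{The Taylor remainder}
Let $\Phi_\ell^J$ be the sum of the terms with $q+k\le J$. Put $r=\eps^{1/80}$ and $r_\ell=r(\ell/\ell_*)^{1/8}$. Then $r^J=\eps^{10}$, and $\eps\sqrt\ell\le\eps^{3/80}r_\ell$ for $\ell\le\ell_*$.

\begin{prop}\label{remainder}
Let $\ell\le\ell_*$ be a level and let $[X]_\ell\le r_\ell$. With high probability, \eqref{iter} is valid for $\ell^2$ steps from $X$, every block of a lower level $\ell'$ starts from a state with $[\,\cdot\,]_{\ell'}\le r_{\ell'}$, and
\[
\|\Phi_\ell(X)-\Phi_\ell^J(X)\|_\ell\le\ell^4r^J .
\]
\end{prop}

\begin{proof}
For $\ell=1$ this is Taylor's theorem, since $\sup_n\|\eps\zeta_n\|\prec\eps$. Suppose that the claim holds at level $\ell$, and let $[X]_{L\ell}\le r_{L\ell}$. Let $X_j$ be the state after $j\le M$ blocks. Each block is independent of the state from which it starts, so Proposition \ref{jets} and \eqref{hyper} apply conditionally. Thus, as long as $[X_j]_\ell\le r_\ell$, the state $X_{j+1}-\bK^TX_j$ is a constant plus a term of norm $\prec\eps\sqrt\ell+r_\ell^2+\ell^4r^J$. Duhamel's formula and Corollary \ref{lin}(ii) give
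\[
[X_{j+1}]_\ell\le CL^{-1/4}r_{L\ell}+N^{o(1)}(\eps\sqrt\ell+r_\ell^2+\eps^2)\le r_\ell .
\]
By induction on $j$, all $M$ blocks are admissible.

Let $Y_j$ be the part of degree at most $J$ of the formal composition of the first $j$ blocks, evaluated at $X$. Thus $Y_M=\Phi^J_{L\ell}(X)$. The bounds on trees give
\[
[Y_j]_\ell\prec r,\qquad \|Y_{j+1}-\Phi^J_\ell(Y_j)\|_\ell\prec r^{J+1}.
\]
By multilinearity, $\Phi^J_\ell-\bK^T$ takes values at $X_j$ and $Y_j$ that differ by $\prec r\|X_j-Y_j\|_\ell$. Since $MrN^{o(1)}\to0$, Duhamel's formula yields
\[
\max_j\|X_j-Y_j\|_\ell\le CM\big(\ell^4r^J+N^{o(1)}r^{J+1}\big).
\]
Passing to $\|\cdot\|_{L\ell}$ costs a factor $CL^{1/4}$, and the result is at most $(L\ell)^4r^J$. In the whole induction we have used at most $N^C$ events, each of high probability uniformly.
\end{proof}

Combining Propositions \ref{jets} and \ref{remainder} with Lemma \ref{flow}, we conclude that
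\begin{equation}\label{block}
\|\Phi_\ell(X)-\cR_\ell(X)-C_\ell\one\|_\ell\prec\ell^{-1/4}r\qquad\text{whenever }[X]_\ell\le r_\ell,\ \ell\le\ell_* .
\end{equation}

\subsection{Proofs of Theorem \ref{thm} and Corollary \ref{cor}}
\begin{proof}[Proof of Theorem \ref{thm}]
Replace $h_0(\eps^2\cdot)$ by an $N$-periodic function that agrees with it on $|x|\le N/4$, is bounded by $\|h_0\|_\infty$, and has Lipschitz constant $O(\eps^2)$. Let $H_t$ solve \eqref{ref} from this function, and write $H^i=H_{iT_*}$. All times below are at most $\eps^{-4-\kappa}$.

\step{Step 1: Bounds on $H$.} Fix a small $s>0$ and divide $[0,t]$ into $O(\eps^{-\kappa-4s})$ intervals of length at most $\eps^{-4+4s}$. By Lemma \ref{flow}, each interval increases the supremum norm by $\prec\eps^s$. As $s$ is arbitrary, $\|H_t\|_\infty\prec\eps^{-\kappa}$.

We claim that
\begin{equation}\label{oscH}
\osc_{\ell_*}H^i\prec\eps^{1/75}.
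\end{equation}
Let $\cS^0$ be the flow \eqref{ref} with $\eps=0$. As long as the oscillation is at most $r$, Lemma \ref{flow} gives $\|H^{i+1}-\cS^0_{T_*}H^i\|_\infty\prec\eps^{1/20}$. Take $n=\min(i,\lceil\eps^{-1/30}\rceil)$. By contraction,
\[
\|H^i-\cS^0_{nT_*}H^{i-n}\|_\infty\prec\eps^{1/60}.
\]
The flow $\cS^0$ does not increase Lipschitz constants, which settles the case $n=i$. It also satisfies $\|\partial_x\cS^0_th\|_\infty\le C(1+\|h\|_\infty)t^{-1/2}$. Indeed, by the Cole--Hopf formula this derivative is $C/t$ times the mean displacement under a Gaussian law tilted by $e^{\lambda h/\nu}$, and the entropy inequality bounds that mean by $C(1+\|h\|_\infty)\sqrt t$. (For $\lambda=0$ the estimate is immediate.) So for $n<i$ the oscillation of $\cS^0_{nT_*}H^{i-n}$ is $\prec\eps^{1/60-\kappa}=\eps^{1/75}$. This is much smaller than $r$, and \eqref{oscH} follows by induction on $i$.

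\step{Step 2: Multiples of $T_*$.} We show by induction that, with high probability,
\begin{equation}\label{grid}
[X^{iT_*}]_{\ell_*}\le r,\qquad \|\hat\theta^{iT_*}-H^i-a_\eps iT_*\|_\infty\le\eps^{1/4}.
\end{equation}
At $i=0$ the first bound holds and the second quantity is $O(\eps^2)$. By \eqref{block}, the contraction property and the interpolation bound, each block increases the second quantity by $\prec\ell_*^{-1/4}\prec\eps^{19/40}$. The number of blocks is $\prec\eps^{-1/5-\kappa}$, and $\frac{19}{40}-\frac15-\kappa>\frac14$. This propagates the second bound. Together with \eqref{oscH}, that bound gives $\osc_{\ell_*}\hat\theta^{iT_*}\prec\eps^{1/75}$. By \eqref{block} and Lemma \ref{flow}, the next state satisfies $[X^{(i+1)T_*}]_{\ell_*}\prec\eps^{1/75}$, which propagates the first.

\step{Step 3: Other times.} Write $t=iT_*+t'$ with $0\le t'<T_*$, and expand $t'$ in base $M$. This divides $[iT_*,t]$ into $\prec1$ blocks of decreasing levels, all admissible by Proposition \ref{remainder}. In particular $[X^t]_1\le r$, which gives \eqref{shape}.

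By \eqref{block}, \eqref{const} and Lemma \ref{flow}, a block of level $\ell$ replaces $\hat\theta$ by $\hat\theta(\cdot+v\ell^2)+a_\eps\ell^2$, up to a uniform error $\prec r$. Likewise $\|H_t-H^i(\cdot+vt')\|_\infty\prec r$, by Lemma \ref{flow} at scale $\sqrt{t'}$. With \eqref{grid} we obtain
\begin{equation}\label{circle}
\|\hat\theta^t-H_t-a_\eps t\|_\infty\prec r .
\end{equation}

\step{Step 4: From the circle to the line.} Given the noise $W$ on $\R$, apply the above to the periodic extension of its restriction to $N$ cells centered at the origin. Compare the two solutions of \eqref{main} in the supremum norm with weight $\exp(-\operatorname{dist}(x,[-N/8,N/8]))$. Their data and forcing agree for $|x|\le N/5$, and $f,g$ are globally Lipschitz. By Gronwall's inequality the solutions differ on $[-N/8,N/8]$ by at most $e^{Ct-c_0N}$, with high probability. Since $t\le\eps^{-4-\kappa}$ and $N\ge\eps^{-5}$, this is at most $e^{-c_0N/2}$. The crests with $|n|\le\eps^{-A}$ therefore agree up to a constant multiple of this error.

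Next, extend $\xi$ from the central period to a white noise on $\R$, using independent noise outside. The same weighted Gronwall argument, now in $L^2(\Omega)$, shows that the two solutions of the stochastic heat equation differ by at most $e^{-c_0N}$ at these $n$, with high probability. By Step 1 the periodic one is at least $\exp(-\eps^{-2\kappa})$, so their logarithms are also exponentially close. (If $\lambda=0$ no logarithm is needed.)

Finally, the solution of \eqref{ref} on $\R$ equals $h(\eps^4t,\eps^2(x+(v+b_\eps)t))$, where $h$ solves \eqref{kpz} from $h_0$. Since $\kappa<1/80$, \eqref{circle} gives \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $h_0=0$ the law of $h(\tau,x)$ does not depend on $x$. By \eqref{pos}, it thus suffices to find the limit law of $h(\tau,0)$ as $\tau=\eps^4t\to\infty$. If $\lambda=0$, this variable is a centered Gaussian of variance $\Gamma^2\sqrt{\tau/2\pi\nu}$.

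If $\lambda\ne0$, then by scaling $(\lambda/\nu)h(\tau,0)$ has the law of $\mathsf h(s,0)$, where $s=\lambda^4\Gamma^4\tau/(2\nu^5)$ and
\[
\partial_s\mathsf h=\tfrac12\partial_x^2\mathsf h+\tfrac12(\partial_x\mathsf h)^2+\xi,\qquad \mathsf h(0,\cdot)=0 .
\]
By the convergence of the KPZ equation to the KPZ fixed point \cite{QS,Vi,Wu}, the variable $2s^{-1/3}(\mathsf h(s,0)+s/24)$ converges in law to the GOE Tracy--Widom distribution. Substituting gives (i).
\end{proof}

\end{document}
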